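# On Symmetry Bases for Model Expansion and the Reducts of Stable Structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** A model expansion problem can have symmetries that no permutation of its domain induces. We show that over interchangeable domains these symmetries come in finitely many kinds. Fix an output vocabulary and the number of interchangeable subdomains of the input. Then there is a *symmetry basis*: a list of permutations of the ground literals, of length independent of the domain size, such that the full symmetry group of *every* theory is generated by domain permutations and members of the list. The basis can be computed in polynomial time, so complete symmetry detection reduces to a constant number of tests. The same proof applies to infinite domains. It shows that every stable structure that is homogeneous in a finite relational language has finitely many reducts, which is the stable case of Thomas's conjecture from 1991.

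## 1 Introduction

Renaming the objects of a problem is only one source of symmetry. A relation can sometimes be transposed, a set of atoms can be negated together, and pairs of objects can behave like interchangeable objects of their own.

Tools that work on a ground theory find such symmetries by computing the automorphisms of a large graph (Crawford et al. 1996; Drescher et al. 2011). No polynomial-time algorithm is known for that task, and the best general bound is $n^{o(\log n)}$ (Hajiaghayi and JafariRaviz 2026). Devriendt et al. (2016) avoid grounding by detecting *local domain symmetry*, which applies a domain permutation to selected argument positions. They observe that this misses some symmetries, and ask which types lie outside their formalism and how to detect them.

Model theory has a parallel question. A *reduct* of a structure is a structure on the same domain whose relations are definable in it. Reducts are counted up to interdefinability. For countable $\omega$-categorical structures, they correspond to the closed permutation groups that contain the automorphism group. Thomas (1991) conjectured that a countable structure that is homogeneous in a finite relational language has only finitely many reducts.

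The conjecture has mostly been verified by classifying the reducts of one structure at a time (Thomas 1996; Junker and Ziegler 2008; Bodirsky and Pinsker 2011). It is also known for monadically stable structures (Bodor 2024), for primitive NIP structures of rank one (Simon 2022), and for primitive actions of the infinite symmetric group (Bodirsky and Bodor 2025). To our knowledge, it has been open for stable structures, and even for structures interpretable in a pure set.

In this paper, we treat both questions with one theorem. Section 3 states it and derives the consequences for model expansion and for Thomas's conjecture. Section 4 shows that every group in question consists of boundedly many *layers* of three kinds. Section 5 uses the layers to construct the symmetry basis, and Section 6 concludes. Appendix A contains the proofs.

## 2 Preliminaries

A model expansion problem $MX(T,I)$ asks for the structures over an output vocabulary $\Sigma$ that expand a finite input structure $I$ to a model of the theory $T$. Its *ground atoms* have the form $P(\bar d)$ or $f(\bar d)=d$, with $P,f\in\Sigma$. We identify a solution with the set of ground literals it satisfies. A *literal symmetry* is a permutation of the ground literals that commutes with negation and maps the set of solutions onto itself. A subdomain is *interchangeable* if all its permutations are automorphisms of $I$.

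Groups act on the right. We give $\mathrm{Sym}(\Omega)$ the topology of pointwise convergence, so for finite $\Omega$ every subgroup is closed. A *bundle* is a surjective equivariant map $J\to X$, and $J_x$ is its fibre over $x$.

Let $D=D_1\sqcup\dots\sqcup D_t$. A *base group* $A$ has one of two forms.

- **Finite case:** each $D_i$ is finite, and $A=\prod_i\mathrm{Alt}(D_i)$.
- **Countable case:** each $D_i$ is a copy of $\mathbb Q$, and $A=\prod_i\mathrm{Aut}(D_i,<)$.

For finite $S\subseteq D$, the pointwise stabilizer $A_S$ is again a base group. The set $S$ *supports* a point of an $A$-set if $A_S$ fixes that point. An $A$-set has *complexity at most $c$* if it has at most $c$ orbits and each point has a support of size at most $c$.

Throughout, $\Omega$ is an $A$-set of complexity at most $c$, and we also write $A$ for its image in $\mathrm{Sym}(\Omega)$. A quantity is *bounded* if it is at most a function of $c$ and $t$. An $A$-set is *bounded* if its complexity is bounded. "Polynomial time" means polynomial in $|D|+|\Omega|$, for fixed $c$ and $t$.

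In the finite case we assume that every $|D_i|$ exceeds a suitable bounded threshold. This loses nothing in our main theorem. If some $D_i$ is below the threshold, drop its factor from $A$. The complexity of $\Omega$ stays bounded, and we use induction on $t$.

**Lemma 2.1.**

(a) Products, invariant subsets and quotients of bounded $A$-sets are bounded. A bounded $A$-set is a bounded $A_S$-set when $|S|$ is bounded.

(b) There are boundedly many isomorphism types of $A$-sets of a given bounded complexity. Between two such sets there are boundedly many invariant relations, and hence boundedly many equivariant maps.

(c) If $X$ is bounded and the fibres of a bundle $J\to X$ have bounded size, then $J$ is bounded. In the countable case, a finite bounded $A$-set has bounded size.

## 3 Symmetries

We use a parity constraint as a running example.

**Example 3.1.** Let $\Sigma=\{E/2\}$, let the input be a bare domain, and let $T$ be
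$$\forall x\,y\,z:\ \mathit{distinct}(x,y,z)\Rightarrow E(x,y)\oplus E(y,z)\oplus E(z,x).$$
Besides domain permutations, there are three evident kinds of literal symmetry. We can transpose $E$. We can permute and negate the unconstrained atoms $E(d,d)$. We can also *switch* at an element $d$, which negates $E(d,e)$ and $E(e,d)$ for all $e\ne d$. Switching is a symmetry because it negates zero or two atoms in each constraint. ▽

### 3.1 Symmetry bases

Longer sentences can impose more intricate constraints, so one might expect ever more kinds of symmetry. Our main theorem rules this out.

**Definition 3.2 (Admissible group).** In the finite case, every group $G$ with $A\le G\le\mathrm{Sym}(\Omega)$ is *admissible*. In the countable case, we also require that $G$ is closed and that the structure formed by the $G$-invariant relations on $\Omega$ is $\omega$-stable.

**Theorem 3.3 (Symmetry basis).** There is a set $\Gamma\subseteq\mathrm{Sym}(\Omega)$ of bounded size such that every admissible group $G$ is the closure of $\langle A,\ G\cap\Gamma\rangle$. In particular, there are boundedly many admissible groups. In the finite case, $\Gamma$ can be computed in polynomial time.

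### 3.2 Symmetry for model expansion

**Corollary 3.4.** For every finite output vocabulary $\Sigma$ and every $t$ there is a number $b$ with the following property. From a partition of a finite domain into $t$ subdomains, one can compute in polynomial time at most $b$ permutations of the ground literals. For every theory $T$, and every input $I$ in which these subdomains are interchangeable, the literal symmetry group of $MX(T,I)$ is generated by

- the permutations of the subdomains, and
- those computed permutations that are literal symmetries of $MX(T,I)$.

The list does not depend on $T$. Nor does the logic matter: $T$ may use aggregates, inductive definitions or stable semantics, as long as it is invariant under isomorphism.

### 3.3 Symmetry of infinite structures

**Corollary 3.5 (Thomas's conjecture, stable case).** Every countable stable structure that is homogeneous in a finite relational language has finitely many reducts. More generally, this holds for every countable $\omega$-stable structure that is interpretable in a structure homogeneous in a finite relational language.

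The second statement includes all structures interpretable in a pure set. Cherlin and Hrushovski (2003) prove strong finiteness theorems for structures with few types over a *fixed* finite language. The difficulty here is that the relations defining a reduct, or a symmetry group, come with no bound on their arity.

Having few orbits on tuples is not enough for these conclusions. The next example is of the kind studied by Ahlbrandt and Ziegler (1991).

**Example 3.6.** Let $V=\mathbb F_2^r$. Let $G_k$ consist of the maps $(v,a)\mapsto(vg,\ a+f(v))$ on $V\times\mathbb F_2$, where $g\in\mathrm{GL}(V)$ and $f$ has degree at most $k$. The number of orbits of $G_0$ on tuples of a given length is bounded independently of $r$. Nevertheless, $G_0<G_1<\dots<G_r$. ▽

## 4 Layers of a symmetry group

We now describe which types of symmetry can occur.

Let $H\le\mathrm{Sym}(\Omega)$. An $H$-set is *derived* if it is obtained from $\Omega$ by boundedly many operations of the following kinds: products, invariant subsets, quotients, and passing to a bundle with fibres of bounded size.

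**Definition 4.1 (Layer).** Let $J\to X$ be a bundle of derived $H$-sets. Let $T_x\le\mathrm{Sym}(J_x)$, for $x\in X$, be groups that $H$ permutes by conjugation. A *layer* is a closed $H$-invariant subgroup $F\le\prod_xT_x$ of one of three kinds.

- *Interchangeability layer:* $F=\prod_xT_x$. In the finite case $T_x=\mathrm{Alt}(J_x)$ with $|J_x|>6$. In the countable case $T_x=\mathrm{Sym}(J_x)$ with $J_x$ infinite.
- *Simple layer:* $F=\prod_xT_x$, the fibres have bounded size, and each $T_x$ is nonabelian simple.
- *Linear layer:* the fibres have bounded size, and all $T_x$ are elementary abelian $p$-groups for one prime $p$.

**Example 4.2 (Example 3.1 continued).** The even permutations of the atoms $E(d,d)$ form an interchangeability layer with one fibre. The switchings generate a linear layer on the bundle that maps each literal to its atom. ▽

**Definition 4.3 (Layered group).** Let $N\le\mathrm{Sym}(\Omega)$ be closed and normalized by $A$. We call $N$ *layered* if it has a series $N=N_0\ge\dots\ge N_s=1$ of bounded length such that

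- each $N_i$ is closed and normal in $NA$, and
- for each $i\ge1$ there is a bundle $J_i\to X_i$ of derived $NA$-sets on which $N_{i-1}$ induces a layer, with kernel $N_i$.

**Theorem 4.4.** Every admissible group is layered. In the finite case, every subgroup of $\mathrm{Sym}(\Omega)$ normalized by $A$ is layered, and its series and bundles can be computed in polynomial time.

The proof assembles known structure theory: the classification of large primitive groups in the finite case, and coordinatization in the countable case.

A linear layer can be any invariant linear code. The next lemma limits these codes.

**Lemma 4.5.** Let $Y$ be a bounded $A$-set and $p$ a prime. Chains of closed submodules of $\mathbb F_p^Y$ have bounded length. Every simple factor of such a chain contains a nonzero vector with a support of bounded size.

The countable case is essentially due to Bojańczyk et al. (2021). The finite case adapts the submodule theorem of James (1978); see Harman (2015) for related periodicity results. We prove both cases.

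## 5 Symmetry detection

A natural candidate for $\Gamma$ is the set of permutations that commute with $A_S$, for a fixed set $S$ of bounded size. These are the permutations definable from a few domain elements, such as transposition and switching in Example 3.1. They do not suffice.

**Example 5.1.** Let $A=\mathrm{Alt}(D)$. Let $\Omega_1$ consist of the ordered pairs of distinct elements of $D$, and let $\Omega_2$ consist of two copies of the unordered pairs. These sets have the same size, so the stabilizer of the partition $\{\Omega_1,\Omega_2\}$ can exchange them. For large $D$, no exchange commutes with $A_S$: an unordered pair outside $S$ has a stabilizer that no ordered pair has. However, all exchanges together form one $A$-invariant coset of $\mathrm{Sym}(\Omega_1)\times\mathrm{Sym}(\Omega_2)$. ▽

We therefore look for permutations that are definable *modulo the symmetries already found*. For a group $N$ normalized by $A$, call a coset $gN\subseteq\mathrm{Sym}(\Omega)$ *$S$-invariant* if $a^{-1}gNa=gN$ for all $a\in A_S$. The following is the central counting step.

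**Theorem 5.2.** If $N$ is layered and $|S|$ is bounded, then $N$ has boundedly many $S$-invariant cosets in $\mathrm{Sym}(\Omega)$. In the finite case they can be listed in polynomial time.

Its proof lifts homomorphisms through one layer at a time. The closest earlier technique is the cohomological analysis of finite covers with a given base and kernel (Ahlbrandt and Ziegler 1991; Evans 1997).

The basis is now built from the bottom up. Fix a set $S$ of bounded size with sufficiently many elements in each $D_i$. Start with $\mathcal L_0=\{1\}$ and $\Gamma=\emptyset$. In round $r$, do the following for each layered group $N\in\mathcal L_r$.

1. List the $S$-invariant cosets of $N$, and add one representative of each to $\Gamma$.
2. For every subset of these representatives, put into $\mathcal L_{r+1}$ the closed group generated by $N$ and the $A$-conjugates of that subset.

Here "layered" is meant with the bounds supplied by Theorem 4.4. We show in the appendix that a bounded number of rounds reaches every admissible group.

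To detect the symmetries of a given problem, it remains to test each member of $\Gamma$. For semantic symmetry of a ground theory, each test is one propositional equivalence check. For syntactic symmetry of an $A$-invariant set of ground clauses, each test takes time polynomial in the size of that set. In both cases the result is the whole symmetry group, and no graph automorphism search is used.

## 6 Conclusion

We showed that a fixed vocabulary over boundedly many interchangeable subdomains admits only boundedly many symmetry groups. All of them are built from three kinds of layers, and a single basis generates them. Over infinite domains, the same argument proves Thomas's conjecture for stable structures.

The general conjecture is not settled here. A natural next case is that of all structures interpretable in $(\mathbb Q,<)$, where ordered layers would have to be added.

Our constants are large, and we have not implemented the construction. Small explicit bases for binary vocabularies would be of practical interest. Finally, detecting a group does not make it easy to break. For graph symmetry, polynomial-time complete breaking would already put graph isomorphism in coNP (Anders et al. 2024).

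## References

Ahlbrandt, G. and Ziegler, M. 1991. What's so special about $(\mathbb Z/4\mathbb Z)^\omega$? *Arch. Math. Logic 31*.

Anders, M., Brenner, S., and Rattan, G. 2024. The complexity of symmetry breaking beyond lex-leader. In *CP 2024*. arXiv:2407.04419.

Bodirsky, M. and Bodor, B. 2025. Structures preserved by primitive actions of $S_\omega$. Preprint.

Bodirsky, M. and Pinsker, M. 2011. Reducts of Ramsey structures. *Contemp. Math. 558*.

Bodor, B. 2024. Classification of $\omega$-categorical monadically stable structures. *J. Symb. Log. 89*.

Bojańczyk, M., Klin, B., and Moerman, J. 2021. Orbit-finite-dimensional vector spaces and weighted register automata. In *LICS 2021*.

Cameron, P. J. 1981. Finite permutation groups and finite simple groups. *Bull. London Math. Soc. 13*.

Cherlin, G., Harrington, L., and Lachlan, A. H. 1985. $\aleph_0$-categorical, $\aleph_0$-stable structures. *Ann. Pure Appl. Logic 28*.

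Cherlin, G. and Hrushovski, E. 2003. *Finite Structures with Few Types*. Princeton University Press.

Crawford, J., Ginsberg, M., Luks, E., and Roy, A. 1996. Symmetry-breaking predicates for search problems. In *KR 1996*.

Devriendt, J., Bogaerts, B., Bruynooghe, M., and Denecker, M. 2016. On local domain symmetry for model expansion. *Theory Pract. Log. Program. 16*.

Drescher, C., Tifrea, O., and Walsh, T. 2011. Symmetry-breaking answer set solving. *AI Commun. 24*.

Evans, D. M. 1997. Computation of first cohomology groups of finite covers. *J. Algebra 193*.

Hajiaghayi, M. and JafariRaviz, M. 2026. Deterministic graph isomorphism in $n^{o(\log n)}$ time. arXiv:2612.39483.

Harman, N. 2015. Stability and periodicity in the modular representation theory of symmetric groups. Preprint.

James, G. D. 1978. *The Representation Theory of the Symmetric Groups*. Springer.

Junker, M. and Ziegler, M. 2008. The 116 reducts of $(\mathbb Q,<,a)$. *J. Symb. Log. 73*.

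Lachlan, A. H. 1987. Structures coordinatized by indiscernible sets. *Ann. Pure Appl. Logic 34*.

Macpherson, H. D. 1991. Interpreting groups in $\omega$-categorical structures. *J. Symb. Log. 56*.

Maróti, A. 2002. On the orders of primitive groups. *J. Algebra 258*.

Scott, L. L. 1980. Representations in characteristic $p$. *Proc. Sympos. Pure Math. 37*.

Seress, Á. 2003. *Permutation Group Algorithms*. Cambridge University Press.

Simon, P. 2022. NIP $\omega$-categorical structures: the rank 1 case. *Proc. London Math. Soc. 125*.

Thomas, S. 1991. Reducts of the random graph. *J. Symb. Log. 56*.

Thomas, S. 1996. Reducts of random hypergraphs. *Ann. Pure Appl. Logic 80*.

## Appendix A Proofs

We use the standard polynomial-time algorithms for permutation groups (Seress 2003) and the following published results. An $\omega$-categorical, $\omega$-stable structure is *disintegrated* if all strictly minimal sets interpretable in it are indiscernible sets.

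**(F1)** (Cameron 1981; Maróti 2002.) Let $H$ be primitive on a finite set $P$, with $|H|\ge|P|^{1+\log_2|P|}$. Unless $H$ is one of four Mathieu groups, we have $\mathrm{Alt}(m)^\ell\le H\le\mathrm{Sym}(m)\wr\mathrm{Sym}(\ell)$, and $P$ is the set of $\ell$-tuples of $k$-subsets of an $m$-set, for some $k\le m/2$.

**(F2)** (Cherlin et al. 1985.) Let $P$ be a countably infinite disintegrated structure with primitive automorphism group $H$. Then there is a transitive imaginary sort $C$ with an invariant partition into finitely many infinite *parts* $I_1,\dots,I_\ell$. The group induced on $C$ contains $\prod_j\mathrm{Sym}(I_j)$, and $P$ is isomorphic to an $H$-orbit of finite subsets of $C$.

**(F3)** (Stable embeddedness; see Cherlin and Hrushovski 2003.) Let $M$ be countable, stable and $\omega$-categorical. If $Y\subseteq M^{eq}$ is definable over a finite tuple $\bar e$, then $\mathrm{Aut}(M/\bar e)$ induces a closed subgroup of $\mathrm{Sym}(Y)$.

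**(F4)** A structure homogeneous in a finite relational language interprets no infinite group (Macpherson 1991). By the classification of strictly minimal sets (Cherlin et al. 1985), every $\omega$-stable structure it interprets is therefore disintegrated.

**(F5)** (Lachlan 1987.) Every countable disintegrated structure is interpretable in $(\mathbb Q,<)$.

### Lemma 2.1

*Proof.* Each orbit of an $A$-set of complexity at most $k$ is a quotient of an orbit of $D^k$. For bounded $k$ and $|S|$, the groups $A$ and $A_S$ have boundedly many orbits on $D^k$. This gives (a).

An invariant relation is a union of orbits on a product. This includes the equivalence relations that define the quotients of $D^k$, so (b) follows.

For (c), note that $A_S$ has no proper subgroup of bounded index in the finite case. In the countable case it has no proper subgroup of finite index, since $\mathrm{Aut}(\mathbb Q,<)$ has none. So a support of $x$ supports every point of $J_x$, and $J$ has boundedly many orbits. In the countable case $A$ acts trivially on any finite $A$-set, whose size is then its number of orbits. ∎

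### Lemma A.1

This is Scott's lemma (Scott 1980), in a form that covers both cases.

*Let each $T_x$ be a finite nonabelian simple group, or let each be $\mathrm{Sym}(\mathbb N)$. Let $F\le\prod_xT_x$ be closed and project onto every factor. Suppose its projections to pairs of factors are closed. Then the indices split into classes such that $F$ is the product of one full diagonal subgroup for each class.*

*Proof.* The factors have no proper nontrivial closed normal subgroups. By Goursat's lemma, the projection of $F$ to a pair is either the full product or the graph of an isomorphism. The second alternative defines an equivalence relation on the indices.

Let $x_1,\dots,x_r$ be pairwise inequivalent. For $j>1$, the kernel of $F\to T_{x_j}$ maps onto $T_{x_1}$. The iterated commutator of these kernels lies in all of them. It still maps onto $T_{x_1}$, which is perfect. By symmetry, $F$ projects onto $T_{x_1}\times\dots\times T_{x_r}$. So $F$ is dense in the product of the diagonals, and it equals that product because it is closed. ∎

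### Theorem 4.4

*Every admissible group is layered. In the finite case, so is every group normalized by $A$, and the layers can be computed in polynomial time.*

*Proof.* Let $G$ be admissible. We construct the series from the top, maintaining a normal subgroup $K$ that starts as $G$. Each step replaces $K$ by its kernel on a derived $G$-set.

In the countable case, the structure of $G$ is interpretable in $(\mathbb Q,<)$, so it is disintegrated by (F4). All sets constructed below are imaginary sorts, and $K$ is always the pointwise stabilizer of a $0$-definable set $U$. Let $Y$ be definable over parameters fixed by $K$. Applying (F3) to $U\cup Y$ shows that $K$ induces a closed group on $Y$. This gives every closedness assertion below.

**Step 1: bundles with fibres of bounded size.** Let $B\to X$ be such a bundle, where $X$ is a derived $G$-orbit fixed pointwise by $K$. We pass from $K$ to its kernel on $B$ through boundedly many layers.

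For one $x\in X$, take a chief series of the group that $G_x$ induces on $B_x$, passing through the group induced by $K$. Denote the part from that term downwards by $L_x^0\ge\dots\ge L_x^r=1$. Transport it to the other fibres by $G$. Let $K_j$ consist of the elements of $K$ that act within $L^j_x$ on every $B_x$.

The group $Q_x=L_x^{j-1}/L_x^j$ acts faithfully on the set of $L_x^j$-orbits of orderings of $B_x$. These sets form a bundle over $X$ with fibres of bounded size. On it, $K_{j-1}$ induces a closed group $F\le\prod_xQ_x$, with kernel $K_j$. If $F$ is trivial, skip this term. If $Q_x$ is abelian, then $F$ is a linear layer.

Otherwise $F$ projects onto every chief factor $Q_x$, because its projections are invariant under $G_x$. Apply Lemma A.1 to the simple factors of the $Q_x$. It gives $F=\prod_zT_z$, with each $T_z$ simple of bounded order. Let $G$ act on the bundle $\bigsqcup_zT_z$ by conjugation. This bundle is derived, since it is a quotient of the bundle whose fibre over $x$ is the disjoint union of the simple factors of $Q_x$. On it, $K_{j-1}$ induces a simple layer, with kernel $K_j$.

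**Step 2: primitive actions.** On each $G$-orbit of $\Omega$, choose a maximal chain of $G$-invariant partitions. These partitions are $A$-invariant, so there are boundedly many. Process the chains in turn, each from coarse to fine.

Suppose $K$ fixes every block of one partition, and let $X$ be the set of these blocks. For $x\in X$, let $P$ be the set of blocks of the next partition inside $x$. By maximality of the chain, $G_x$ induces a primitive group $H$ on $P$. Let $S$ be a support of $x$ of bounded size, so that $P$ is a bounded $A_S$-set.

If $A_S$ acts trivially on $P$, then $|P|$ is bounded and Step 1 applies. Otherwise we claim the following. The set $P$ is an orbit of finite subsets of a transitive $H$-set $C$ with boundedly many parts. The group $H$ contains the product of the alternating groups on the parts in the finite case, and of the symmetric groups in the countable case.

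*Finite case.* Let $n$ be the largest degree of a factor of $A_S$ that acts nontrivially on $P$. Then $|P|\le n^u$ for a bounded $u$, and $H$ contains $\mathrm{Alt}(n)$. Since $n$ is large, (F1) applies. Let $C$ consist of the $\ell$ copies of the $m$-set. As $\ell\le\log_2|P|<n$, the group $\mathrm{Alt}(n)$ preserves each part, and so $m\ge n$. Now $m^\ell\le|P|$ gives $\ell\le u$.

*Countable case.* Here $P$ is infinite, and (F2) provides $C$.

In both cases, every element of $C$ is the only common element of some two members of $P$, possibly equal. So $C$ is a quotient of an invariant subset of $P^2$. In the countable case, Lemma 2.1 therefore bounds the number of parts. This proves the claim.

**Step 3: interchangeability layers.** Transporting $C$ over $X$ gives a derived $G$-set. Apply Step 1 to the bundle of parts over $X$. In the finite case, also apply it to the bundle whose fibre over a part consists of the two parity classes of its orderings.

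The new group $K$ preserves every part $I$, and in the finite case acts on it by even permutations. It induces on $I$ a closed normal subgroup of $\mathrm{Alt}(I)$ or $\mathrm{Sym}(I)$, respectively. Since $G$ is transitive on the parts, $K$ is either trivial on all parts or full on all parts.

In the second case Lemma A.1 applies. An isomorphism between two of these alternating or symmetric groups is induced by a unique bijection between their parts. Identify the parts in each diagonal class along these bijections. By uniqueness, this is a $G$-invariant equivalence relation. On the quotient, $K$ induces an interchangeability layer. Its kernel fixes every copy of $C$ pointwise, and hence every block of the next partition.

After boundedly many steps, $K$ fixes $\Omega$ pointwise. So $G$ is layered.

**The finite case.** Let $N$ be normalized by $A$. Apply the above to $G=NA$, and intersect the series with $N$. A $G$-invariant subgroup of a linear layer is a linear layer. A $G$-invariant subgroup of any other layer is a subproduct, so it is a layer over an invariant subset of $X$. Hence $N$ is layered.

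All derived sets have polynomial size. The set $C$ and its parts are found by trying the boundedly many $A_S$-invariant partial equivalence relations on $P^2$, and checking the induced groups. The other operations are computations of blocks, kernels, projections and intersections with normal subgroups. ∎

### Lemma 4.5

*For a bounded $A$-set $Y$, chains of closed submodules of $\mathbb F_p^Y$ have bounded length, and their simple factors contain nonzero vectors with supports of bounded size.*

*Proof.* Each orbit of $Y$ is a quotient of an orbit of $j$-tuples of distinct elements, with $j$ bounded. So $\mathbb F_p^Y$ embeds in a bounded direct sum of the corresponding modules, and we may assume that $Y$ is such an orbit.

Write tuples as tensors. A *cog* is a vector $(x_1-y_1)\otimes\dots\otimes(x_j-y_j)$ with $2j$ distinct entries. A *cycle* is a vector killed by each of the $j$ linear maps that delete one position. Every cog is a cycle.

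**Countable case.** Order $D$ by putting the $D_i$ one after another, and take the tuples in $Y$ to be increasing. By Pontryagin duality, we may work with the module $M$ of finitely supported vectors. It suffices to show that $M$ has bounded length, and that each composition factor has a nonzero linear functional with a support of bounded size.

Here we use only cogs with $y_1<x_1<\dots<y_j<x_j$, where $x_i$ and $y_i$ lie in the same copy of $\mathbb Q$. These form one $A$-orbit.

Every nonzero submodule contains a cog. To see this, let a tuple $\bar x$ occur in a vector $v$. For each $i$, choose $y_i$ just below $x_i$ and above all smaller entries of $v$. For any set of indices, some element of $A$ replaces these $x_i$ by $y_i$ and fixes the other entries of $v$. In the alternating sum of these images of $v$, every tuple other than $\bar x$ cancels. The sum is a nonzero multiple of a cog.

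Every cycle is a linear combination of cogs. Let $\bar x$ be the lexicographically greatest tuple in a cycle. For each $i$, the cycle contains another tuple that differs from $\bar x$ only at position $i$. Its entry $y_i$ there is below $x_i$, and above $x_{i-1}$ if $i>1$. Subtracting a multiple of the resulting cog lowers the greatest tuple and introduces no new entries. So the process terminates.

Thus the cycles form a simple submodule, on which some coordinate functional is nonzero. The quotient by this submodule embeds in a sum of $j$ modules of $(j-1)$-tuples. Induction on $j$ finishes this case.

**Finite case.** First consider $\mathrm{Sym}(n)$, with $n\ge3j$, acting on the module $M_j$ spanned by the $j$-tuples of distinct elements.

*Every cycle is a sum of cycles that each involve at most $2j$ of its entries.* We use induction on $j$, and then on the number of entries. Suppose a cycle $v$ involves more than $2j$ entries, and let $u$ be one of them. Take the tuples of $v$ that have $u$ at position $i$, and delete that position. This gives a cycle in $M_{j-1}$. By induction it is a sum of cycles $w$, each involving at most $2j-2$ of its entries.

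For each $w$, choose an entry $y\ne u$ of $v$ that does not occur in $w$. Subtract from $v$ the cycle obtained by inserting $u-y$ at position $i$ of $w$. Doing this for all $i$ and $w$ eliminates $u$, which proves the assertion.

If a cycle $v=\sum v_{\bar x}\bar x$ involves at most $2j$ entries, choose new distinct elements $y_1,\dots,y_j$. Then
$$v=\sum_{\bar x}v_{\bar x}\,(x_1-y_1)\otimes\dots\otimes(x_j-y_j),$$
because every other term of the expansion factors through a deletion map. So the cycles are exactly the span $Z$ of the cogs, and $M_j/Z$ embeds in $M_{j-1}^{\oplus j}$.

The module $M_j$ is induced from the regular module of $\mathrm{Sym}(j)$, viewed as a module for $\mathrm{Sym}(j)\times\mathrm{Sym}(n-j)$. It therefore has a filtration with at most $j!$ factors $M_E$, each induced from a simple $\mathrm{Sym}(j)$-module $E$. Each $M_E$ is also a quotient of $M_j$.

Fix $j$ disjoint transpositions $\tau_i$, and put $e=\prod_i(1-\tau_i)$. Let $Z_E$ be the submodule generated by $M_Ee$. It is the image of $Z$, so $M_E/Z_E$ is a subquotient of $M_{j-1}^{\oplus j}$.

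Let $R_E$ be the submodule of vectors killed by all conjugates of $e$. It is the annihilator of $Z_{E^*}$ under the duality between $M_E$ and $M_{E^*}$. Since $M_{j-1}$ is self-dual, $R_E$ is also a subquotient of $M_{j-1}^{\oplus j}$.

As a vector space, $M_E$ has one copy of $E$ for each $j$-subset. The element $e$ kills the copies whose subset misses one of the $j$ transposed pairs. It follows that $M_Ee\cong E$, where $\mathrm{Sym}(j)$ acts by permuting the pairs. Since $E$ is simple, every submodule of $M_E$ either lies in $R_E$ or contains $Z_E$. So $Z_E/(Z_E\cap R_E)$ is zero or simple, and it is generated by a vector supported by $2j$ points.

By induction on $j$, the module $M_j$ has bounded length, and each composition factor has a nonzero vector supported by at most $2j$ points.

For $\prod_i\mathrm{Sym}(D_i)$, the module of $Y$ is an outer tensor product of such modules. Simple modules of symmetric groups are absolutely simple, so both conclusions carry over. Finally, $A$ is a normal subgroup of index $2^t$. By Clifford's theorem, each simple module restricts to a sum of at most $2^t$ conjugate simple $A$-modules. A nonzero vector with bounded support projects nontrivially to one summand, and conjugation gives such a vector in every summand. ∎

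### Theorem 5.2

*If $N$ is layered and $|S|$ is bounded, then $N$ has boundedly many $S$-invariant cosets, and in the finite case they can be listed in polynomial time.*

*Proof.* Write $B=A_S$, and put $\varphi_g(a)=g^{-1}ag$ for $a\in B$. The coset $gN$ is $S$-invariant exactly when $\varphi_g(a)\in aN$ for all $a\in B$. From now on we consider only such $g$.

Replacing $g$ by $gn$, with $n\in N$, conjugates $\varphi_g$ by $n$. The map $\varphi_g$ determines $g$ up to the centralizer of $B$ in $\mathrm{Sym}(\Omega)$. This centralizer has bounded order by Lemma 2.1(b). So it suffices to bound the number of $N$-conjugacy classes of the homomorphisms $\varphi_g:B\to NA$.

The $B$-set $\Omega$ with the action $\varphi_g$ is isomorphic, through $g$, to the original $B$-set $\Omega$. The sets $J_i$ are derived. So Lemma 2.1 gives a bounded $c^*$, independent of $g$, such that every $J_i$ has complexity at most $c^*$ under $\varphi_g$.

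We construct sets $\Phi_i$ of homomorphisms $B\to NA/N_i$, of bounded size, such that every $\varphi_g$ reduces modulo $N_i$ to an $N$-conjugate of a member of $\Phi_i$. The set $\Phi_0$ contains only $a\mapsto aN$.

**Lifting through one layer.** Let $\varphi\in\Phi_{i-1}$. Write $J\to X$ for the $i$-th bundle and $F\le\widehat F=\prod_xT_x$ for its layer. The group $N_{i-1}$ fixes $X$ pointwise and induces $F$ on $J$. So $\varphi$ defines an action of $B$ on $X$. For each $a\in B$, it also defines a coset $\varphi(a)F$ of permutations of $J$.

Let $J'\to X$ be a bundle of $B$-sets, where $J'$ has complexity at most $c^*$. By Lemma 2.1(b), there are boundedly many of these up to isomorphism over $X$. If there is one at all, then $X$ is a bounded $B$-set.

Let $\mathcal B$ be the set of bijections $f:J'\to J$ that map each $J'_x$ to $J_x$. The group $B$ acts on $\mathcal B/F$ by
$$fF\ \mapsto\ a^{-1}f\,\varphi(a)F .$$
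A coset $fF$ is fixed exactly when $f^{-1}af\in\varphi(a)F$ for all $a$.

In that case, let $\psi_f(a)$ be the element of $NA/N_i$ that lies above $\varphi(a)$ and acts on $J$ as $f^{-1}af$. It is unique because $N_{i-1}/N_i$ acts faithfully on $J$. Hence $\psi_f$ is a homomorphism. Changing $f$ within its coset conjugates $\psi_f$ by an element of $N_{i-1}$.

Conversely, suppose $\varphi_g$ reduces to $\varphi$ modulo $N_{i-1}$. Take $J'$ isomorphic to $J$ with the action $\varphi_g$, and let $f$ be the isomorphism. Then $fF$ is fixed, and $\varphi_g$ reduces to $\psi_f$ modulo $N_i$.

We may therefore let $\Phi_i$ contain one $\psi_f$ for each $\varphi$, each $J'$ and each fixed coset. It remains to bound the number of fixed cosets.

**Counting fixed cosets.** An element of $\mathcal B/\widehat F$ chooses, for each $x$, a bijection $J'_x\to J_x$ modulo $T_x$. In every kind of layer, $T_x$ has bounded index in $\mathrm{Sym}(J_x)$. So there are boundedly many choices at each $x$. A $B$-fixed element is determined by its choices at one point from each orbit on $X$. Hence $\mathcal B/\widehat F$ has boundedly many fixed elements. This settles interchangeability layers and simple layers, where $F=\widehat F$.

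In a linear layer, $\widehat F$ is abelian, and $B$ acts on it by conjugation through $\varphi$. Two fixed elements of $\mathcal B/F$ with the same image in $\mathcal B/\widehat F$ differ by a $B$-fixed vector of $\widehat F/F$.

Let $Y$ be the disjoint union of the dual spaces $T_x^*$. It is a bounded $B$-set by Lemma 2.1(c), and evaluation embeds $\widehat F$ as a closed submodule of $\mathbb F_p^Y$. Apply Lemma 4.5 to the base group $B$. It bounds the length of $\widehat F/F$, and hence the dimension of its space of fixed vectors. The prime $p$ is bounded because the fibres have bounded size. So there are boundedly many fixed cosets.

Since the series has bounded length, $\Phi_s$ has bounded size, as required.

**The algorithm.** In the finite case, store homomorphisms by their values on generators of $B$. The bundles $J'$ can be listed as in the proof of Lemma 2.1. The fixed elements of $\mathcal B/\widehat F$ are found by trying the choices at orbit representatives. For a linear layer, the fixed elements of $\mathcal B/F$ above each of them are the solutions of a linear system over $\mathbb F_p$. Each $\psi_f$ is then obtained by constructive membership testing.

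Finally, for each $\varphi\in\Phi_s$, list the boundedly many $g$ with $\varphi_g=\varphi$. These are the isomorphisms between two actions of $B$ on $\Omega$, and each is determined by the images of orbit representatives. Their cosets are all the $S$-invariant cosets. ∎

### Theorem 3.3

*There is a set $\Gamma$ of bounded size, computable in polynomial time in the finite case, such that every admissible $G$ is the closure of $\langle A,G\cap\Gamma\rangle$.*

*Proof.* Let $G$ be admissible, and take its series from Theorem 4.4. Refine every linear layer by a maximal chain of closed $A$-submodules, and take preimages in $G$. As in the previous proof, the layer embeds in $\mathbb F_p^Y$ for a bounded $A$-set $Y$. By Lemma 4.5, we obtain a chain
$$1=G^{(0)}\le G^{(1)}\le\dots\le G^{(q)}=G$$
of bounded length. Its terms are closed and normalized by $A$, and each is normal in the next.

Every term is layered. Its top layer is a layer of $G$ or a closed $A$-submodule of a linear layer of $G$, and its lower layers are those of $G$. In the second case the term centralizes its top layer, so $A$-invariance is all that is needed.

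Each factor $G^{(r+1)}/G^{(r)}$ is topologically generated by elements that have supports of bounded size under conjugation by $A$.

- In an interchangeability layer, use the 3-cycles of a single fibre in the finite case, and the transpositions in the countable case.
- In a simple layer, use the elements of the groups $T_x$. They form a bounded $A$-set by Lemma 2.1(c).
- In a simple factor of a linear layer, use the $A$-orbit of the vector given by Lemma 4.5.

All bounds are independent of $G$. So we can choose $S$, of bounded size, such that $A$ can move each of these supports into $S$. Then $G^{(r+1)}$ is the closure of the group generated by $G^{(r)}$ and the $A$-conjugates of those $S$-invariant cosets of $G^{(r)}$ that lie in $G^{(r+1)}$. In the countable case this uses the open mapping theorem for Polish groups, which identifies the topology of each factor with that of the corresponding layer or module.

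Now run the construction of Section 5 for as many rounds as the bound on $q$. By Theorem 5.2, every $\mathcal L_r$ and the set $\Gamma$ have bounded size. By induction, $G^{(r)}\in\mathcal L_r$ for $r\le q$. The representatives used to pass from $G^{(r)}$ to $G^{(r+1)}$ lie in $G\cap\Gamma$. Hence $G$ is the closure of $\langle A,G\cap\Gamma\rangle$.

In the finite case, Theorems 4.4 and 5.2 make each round polynomial. ∎

### Corollary 3.4

*Proof.* Let $\Omega$ be the set of ground literals, and let $A$ be the product of the alternating groups on the $t$ subdomains. The complexity of $\Omega$ is bounded in terms of $\Sigma$ and $t$. Every permutation of the subdomains preserves $I$, and so maps solutions to solutions. Hence the literal symmetry group contains $A$, and Theorem 3.3 applies. ∎

### Corollary 3.5

*Proof.* A stable structure that is homogeneous in a finite relational language is $\omega$-stable, by quantifier elimination. So it suffices to prove the second statement. Let $M$ be as in that statement, with domain $\Omega$.

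The structure $M$ is $\omega$-categorical, and it is disintegrated by (F4). By (F5) it is interpretable in $(\mathbb Q,<)$. The stabilizer $A$ in $\mathrm{Aut}(\mathbb Q,<)$ of the parameters of this interpretation is a base group. It acts on $\Omega$ by automorphisms of $M$, with finite complexity.

Every reduct of $M$ is $\omega$-stable, so its automorphism group is admissible. By Theorem 3.3 there are finitely many such groups. By the Ryll-Nardzewski theorem, reducts with the same automorphism group are interdefinable. Hence $M$ has finitely many reducts. ∎
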